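\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[top=1.2in,bottom=1.2in,left=1in,right=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{THA}{Theorem A}
\newtheorem*{THB}{Theorem B}
\newtheorem*{THC}{Theorem C}
\newtheorem*{THD}{Theorem D}

\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\cO}{\mathcal O}

\title[Finiteness for negatively curved K\"ahler manifolds]{On the finiteness problem for negatively curved K\"ahler manifolds}
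\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\thanks{\textit{Keywords}: K\"ahler manifolds, negative curvature, Euler characteristic, Chern numbers, Hodge theory, ample cotangent bundle.}
\subjclass[2020]{Primary: 32Q05; Secondary: 14C17, 14J10, 32Q55, 57R20.}

\begin{abstract}
We prove that the compact K\"ahler manifolds of negative sectional curvature with given dimension and given Euler characteristic fall into finitely many deformation classes, and hence into finitely many diffeomorphism types. No pinching condition and no bound on the volume are assumed. This follows from an inequality $K_X^n\leq C_n|e(X)|$, with an explicit constant, which we establish for all compact complex submanifolds of nonpositively curved complete K\"ahler manifolds whose Euler characteristic $e(X)$ is not zero. We deduce that the Betti numbers and the simplicial volume of these manifolds are bounded linearly by $|e(X)|$. We also show that projective manifolds with ample cotangent bundle and bounded Betti numbers form a bounded family.
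\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$ and let $e(X)$ be its topological Euler characteristic. We say that $X$ is \emph{negatively curved} if it carries a K\"ahler metric of negative sectional curvature. The basic examples are the compact quotients of the complex ball. For them $|e(X)|$ is proportional to the volume, so that, by a theorem of Wang \cite{Wan}, only finitely many have a given Euler characteristic. There are also negatively curved manifolds which are not ball quotients. The first ones are due to Mostow and Siu \cite{MS}, and examples are now known in every dimension (see \cite{Der} and \cite{StT}). By the \emph{finiteness problem} we mean the question whether $n$ and $e(X)$ determine the topology of an arbitrary negatively curved K\"ahler manifold up to finitely many possibilities.

The finiteness theorems of Riemannian geometry, such as Gromov's \cite{Gro1}, require a lower bound on the curvature and an upper bound on the volume, and neither is given here. In fact, for Riemannian manifolds of nonpositive curvature the answer is negative: Dehn filling produces infinitely many such manifolds which are homology $4$-spheres (see \cite{RaT}). On the K\"ahler side, the problem is close to the rigidity problem of Yau \cite{Yau2}, which asks whether a negatively curved K\"ahler manifold is determined by its topology, up to complex conjugation. Siu \cite{Siu} proved this under a stronger curvature assumption.
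\medskip

Our approach goes through the canonical volume $K_X^n$. A negatively curved manifold has ample cotangent bundle, and for such manifolds it is classical that $|e(X)|\leq K^n_X$. What one needs for finiteness is an inequality in the opposite direction. Setting
$$\gamma_n:=\frac{n(3n-1)}{2}\qquad\mbox{and}\qquad C_n:=\frac{2(n+1)}{n}\,\gamma_n^{\,n-2},$$
we obtain it in the following form.

\begin{THA}[Theorem \ref{THM:main}]
Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$ with $e(X)\neq0$. Suppose that
\begin{enumerate}
\item the cotangent bundle $\Omega^1_X$ is nef;
\item $(-1)^{n-p}\chi(X,\Omega_X^p)\geq0$ for every $p$.
\end{enumerate}
Then $K_X$ is ample and $|e(X)|\leq K_X^n\leq C_n|e(X)|$.
\end{THA}

The argument is short. We look at the numbers $a_k=c_k(\Omega_X^1)\cdot K_X^{n-k}$, which go from $a_0=K_X^n$ to $a_n=|e(X)|$. By the Hodge--Riemann relations of Ross and Toma \cite{RT}, the first assumption makes this sequence log-concave. Hence all the ratios $a_{k-1}/a_k$ are bounded by the last one. The last ratio involves only $c_n$ and $c_1c_{n-1}$, and by a formula of Libgober and Wood \cite{LW} both these Chern numbers are determined by the Hodge numbers. Under the second assumption, their formula expresses $a_{n-1}/a_n$ through the variance of a probability distribution on $\{0,\dots,n\}$, and this variance is at most $n^2/4$.

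The two assumptions hold for every compact complex submanifold of a complete K\"ahler manifold of nonpositive sectional curvature. For the second one this is a consequence of the $L^2$-vanishing theorems of Gromov \cite{Gro3}, Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ}. We then get a positive answer to the finiteness problem in all dimensions.

\begin{THB}[Theorem \ref{THM:finiteness} and Corollary \ref{COR:strong}]
Fix $n\geq2$ and $N>0$. The negatively curved compact K\"ahler manifolds of dimension $n$ with $|e(X)|\leq N$ form finitely many deformation classes, and so finitely many diffeomorphism types. The same holds for those of nonpositive sectional curvature with $0<|e(X)|\leq N$.\\
Those whose curvature is strongly negative in the sense of Siu are finite in number up to biholomorphism.
\end{THB}

In particular, the negatively curved K\"ahler structures on a given homotopy type lie in finitely many deformation classes. This does not solve Yau's problem: we prove neither that there is only one class, nor that each class consists of a single manifold.

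Since the bound in Theorem A is linear, it also gives quantitative information on the topology.

\begin{THC}[Theorem \ref{THM:linear}]
There is a constant $D_n$, depending only on $n$, with the following property. If $X$ is a negatively curved compact K\"ahler manifold of dimension $n$, then the sum of its Betti numbers over any field, the minimal number of generators of $\pi_1(X)$, the simplicial volume of $X$ and the order of $\operatorname{Aut}(X)$ are all at most $D_n|e(X)|$.
\end{THC}

Bounds for Chern numbers in terms of topology have been studied from several sides. The results closest to ours are the following.
\begin{itemize}
\item For $n=2$ the upper bound in Theorem A is the Bogomolov--Miyaoka--Yau inequality. For $n=3$ it follows at once from Yau's inequality \cite{Yau1} and Riemann--Roch. Other bounds in low dimension can be found in \cite{Kot1} and \cite{CT}.
\item Li \cite{Li} combined Gromov's theorem on the signs of the numbers $\chi(\Omega^p_X)$ with the Libgober--Wood formula and its higher analogues, and obtained Chern number inequalities for K\"ahler hyperbolic manifolds. Our Lemma \ref{LEM:variance} rests on the same combination.
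\item Demailly, Peternell and Schneider \cite{DPS} bounded all the Chern numbers of a nef vector bundle from above by $c_1^n$. Positivity of Chern numbers in nonpositive curvature is studied further in \cite{LZ}.
\item Kotschick \cite{Kot2} showed that a linear combination of Chern numbers is bounded in terms of Betti numbers, on all projective manifolds, only if it is a combination of the $\chi(\Omega_X^p)$. This excludes $c_1^n$ for $n\geq3$. Schreieder and Tasin \cite{ST} found unbounded Chern numbers even on a fixed smooth manifold.
\end{itemize}

To our knowledge, no upper bound for $K_X^n$ in terms of topological data was known for negatively curved K\"ahler manifolds of arbitrary dimension. Our method gives such a bound also when there is no assumption on the curvature, provided that the cotangent bundle is ample.

\begin{THD}[Theorem \ref{THM:betti} and Corollary \ref{COR:ample}]
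Let $X$ be a projective manifold of dimension $n\geq3$ with ample cotangent bundle, and let $b(X)$ be the sum of its Betti numbers. Then
$$K_X^n\leq C_n\,b(X)^{n-2}.$$
Consequently, such manifolds with given Betti numbers form finitely many deformation classes.
\end{THD}

Section \ref{SEC:prelim} collects the results from the literature that we need, and Section \ref{SEC:chern} contains the proof of Theorem A. In Section \ref{SEC:curvature} we pass to nonpositive curvature: Theorem B is proved in Subsection \ref{SUB:finiteness} and Theorem C in Subsection \ref{SUB:linear}. Section \ref{SEC:ample} is devoted to Theorem D. We close with some questions in Section \ref{SEC:questions}.

\section{Notation and Preliminaries}
\label{SEC:prelim}

Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\geq2$. We write $b(X)$ for the sum of its Betti numbers and we set
$$a_k(X):=c_k(\Omega_X^1)\cdot K_X^{n-k}\qquad\mbox{and}\qquad h_p(X):=(-1)^{n-p}\chi(X,\Omega_X^p),$$
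for $0\leq k,p\leq n$. We drop $X$ from the notation when it is clear. Thus
$$a_0=a_1=K_X^n,\qquad a_{n-1}=(-1)^nc_1(X)c_{n-1}(X),\qquad a_n=(-1)^ne(X).$$
The Hodge decomposition gives
\begin{equation}
\label{EQ:sum}
\sum_{p=0}^nh_p=a_n\qquad\mbox{and}\qquad\sum_{p=0}^n|h_p|\leq b(X).
\end{equation}

\begin{definition}
Two compact complex manifolds belong to the same {\textnormal{deformation class}} if they are joined by a finite chain of manifolds in which any two consecutive ones are fibers of a smooth proper holomorphic family over a connected base.
\end{definition}

By Ehresmann's theorem, manifolds in the same deformation class are diffeomorphic. Let us first recall two results on the Chern classes of positive vector bundles. Our general reference for ample and nef bundles is \cite{Laz}.

\begin{fact}
\label{FACT:positivity}
Let $E$ be a vector bundle of rank $n$ on $X$ and let $0\leq k\leq n$.
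\begin{enumerate}
\item If $X$ is projective, $E$ is ample and $H$ is an ample divisor, then $c_k(E)\cdot H^{n-k}>0$ {\textnormal{(\cite{BG})}}.
\item If $E$ is nef, then $0\leq c_k(E)\cdot c_1(E)^{n-k}\leq c_1(E)^n$ {\textnormal{(\cite[Section 2]{DPS})}}.
\end{enumerate}
\end{fact}

\begin{fact}[Ross--Toma, \cite{RT}]
\label{FACT:RT}
Let $W$ be a projective manifold of dimension $d$ and let $F$ be an ample vector bundle on $W$ of rank at least $d-2$. Then the symmetric form
$$(u,v)\longmapsto\int_Wc_{d-2}(F)\,u\,v$$
on $H^{1,1}(W,\bR)$ is nondegenerate and has exactly one positive eigenvalue.
\end{fact}

The link with the Hodge numbers is the following consequence of the Hirzebruch--Riemann--Roch theorem.

\begin{fact}[Libgober--Wood, \cite{LW}]
\label{FACT:LW}
One has
$$\sum_{p=0}^n(-1)^p\binom{p}{2}\chi(X,\Omega_X^p)=\frac{n(3n-5)}{24}\,c_n(X)+\frac{1}{12}\,c_1(X)c_{n-1}(X).$$
\end{fact}

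The curvature will enter through $L^2$-cohomology. The case of a bounded primitive in the second statement below is due to Gromov \cite{Gro3}.

\begin{fact}[Cao--Xavier \cite{CX}, Jost--Zuo \cite{JZ}]
\label{FACT:L2}
Let $(M,\omega)$ be a complete K\"ahler manifold and let $r$ be the distance from a fixed point.
\begin{enumerate}
\item If $M$ is simply connected and has nonpositive sectional curvature, then $\omega=d\beta$, for a $1$-form $\beta$ with $|\beta|\leq c(1+r)$ for some constant $c$.
\item If $\omega=d\beta$ with $|\beta|\leq c(1+r)$, then $M$ has no nonzero $L^2$ harmonic form of degree different from its complex dimension.
\end{enumerate}
\end{fact}

Finally, we need some standard properties of canonically polarized manifolds.

\begin{fact}
\label{FACT:canonical}
Suppose that $K_X$ is ample.
\begin{enumerate}
\item There is a K\"ahler metric on $X$ with $\operatorname{Ric}(\omega)=-\omega$ {\textnormal{(\cite{Aub}, \cite{Yau1})}}, and Yau's inequality $K_X^n\leq\frac{2(n+1)}{n}\,a_2(X)$ holds {\textnormal{(\cite{Yau1})}}.
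\item There is a positive integer $m$, depending only on $n$, such that $mK_X$ is very ample {\textnormal{(\cite{Dem})}}.
\end{enumerate}
\end{fact}

\begin{remark}
\label{REM:bounded}
It follows that the manifolds of dimension $n$ with $K_X$ ample and $K_X^n\leq v$ form finitely many deformation classes, for every $v$. Indeed, after a general projection, they are all smooth subvarieties of $\bP^{2n+1}$ of degree at most $m^nv$. By the theory of Chow varieties {\textnormal{(see \cite[Chapter I]{Kol})}}, these subvarieties occur as fibers of finitely many smooth projective families over connected bases.
\end{remark}

\section{Chern numbers and Hodge numbers}
\label{SEC:chern}

This section is devoted to the inequality on which everything else depends.

\begin{theorem}
\label{THM:main}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$ such that
$$\Omega_X^1\mbox{ is nef},\qquad e(X)\neq0\qquad\mbox{and}\qquad h_p(X)\geq0\ \mbox{ for all }p.$$
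Then $K_X$ is ample and
$$|e(X)|\leq K_X^n\leq\frac{2(n+1)}{n}\left(\frac{n(3n-1)}{2}\right)^{n-2}|e(X)|.$$
\end{theorem}

We divide the proof into three lemmas. The first one is well known.

\begin{lemma}
\label{LEM:ample}
If $\Omega^1_X$ is nef and $e(X)\neq0$, then $X$ is projective, $K_X$ is ample and $0<a_n=|e(X)|\leq K_X^n$.
\end{lemma}

\begin{proof}
The inequalities follow from Fact \ref{FACT:positivity}(2). The line bundle $K_X$ is then nef with positive top self-intersection, so it is big (see \cite{DP}). Hence $X$ is Moishezon and K\"ahler, and therefore projective.

There are no rational curves on $X$, since a nonconstant map $f:\bP^1\to X$ would give a nonzero morphism from the nef bundle $f^*\Omega_X^1$ to $\cO_{\bP^1}(-2)$. Write $K_X\equiv A+D$, where $A$ is an ample $\bQ$-divisor and $D$ is an effective one. For a small rational $\varepsilon>0$ the pair $(X,\varepsilon D)$ is klt. Since $X$ has no rational curves, $K_X+\varepsilon D$ is nef by the cone theorem (\cite[Theorem 3.7]{KM}). Thus $(1+\varepsilon)K_X\equiv(K_X+\varepsilon D)+\varepsilon A$ is ample.
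\end{proof}

The second lemma says that the Chern numbers of a nef bundle are controlled by the last two. It comes from the higher rank Khovanskii--Teissier inequalities of \cite{RT}, whose derivation from Fact \ref{FACT:RT} we recall for the convenience of the reader.

\begin{lemma}
\label{LEM:ratio}
Let $X$ be projective, let $E$ be a nef vector bundle of rank $n$ and let $H$ be a nef divisor on $X$. Set $x_k:=c_k(E)\cdot H^{n-k}$ and suppose that $x_n>0$. Then
\begin{equation}
\label{EQ:ratio}
x_j\leq x_n\left(\frac{x_{n-1}}{x_n}\right)^{n-j}\qquad\mbox{for }0\leq j\leq n.
\end{equation}
\end{lemma}

\begin{proof}
Let us first suppose that $E$ and $H$ are ample. All the $x_k$ are then positive, by Fact \ref{FACT:positivity}(1). We claim that
\begin{equation}
\label{EQ:logconcave}
x_{k-1}\,x_{k+1}\leq x_k^2\qquad\mbox{for }1\leq k\leq n-1.
\end{equation}
The two sides have the same degree in $H$, so we may assume that $H$ is very ample. Let $Z\subseteq X$ be the intersection of $n-k-1$ general members of $|H|$. It is smooth and connected, of dimension $k+1$. We consider
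$$W:=Z\times\bP^{n-k+1}\qquad\mbox{and}\qquad F:=E_{|Z}\boxtimes\cO(1).$$
The manifold $W$ has dimension $n+2$. The bundle $F$ has rank $n$, and it is ample because its tautological line bundle on $\bP(F)=\bP(E_{|Z})\times\bP^{n-k+1}$ is the exterior product of two ample line bundles. If $t$ is the hyperplane class of $\bP^{n-k+1}$, we have
$$c_n(F)=\sum_{i=0}^nc_i(E_{|Z})\,t^{n-i}.$$
Let $q$ be the form of Fact \ref{FACT:RT}. Extracting the coefficient of $t^{n-k+1}$, we find
$$q(H,H)=x_{k-1},\qquad q(H,t)=x_k,\qquad q(t,t)=x_{k+1}.$$
If \eqref{EQ:logconcave} failed, $q$ would be positive definite on the plane spanned by $H$ and $t$, against Fact \ref{FACT:RT}. This proves the claim.

By \eqref{EQ:logconcave}, the ratio $x_{k-1}/x_k$ is a nondecreasing function of $k$. Therefore
$$\frac{x_j}{x_n}=\prod_{k=j+1}^n\frac{x_{k-1}}{x_k}\leq\left(\frac{x_{n-1}}{x_n}\right)^{n-j},$$
which is \eqref{EQ:ratio}.

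We now pass to the nef case. Fix an ample divisor $A$ on $X$ and an integer $s>0$. By the Bloch--Gieseker covering construction (\cite[Theorem 4.1.10]{Laz}), there are a projective manifold $X'$, a finite surjective map $\pi:X'\to X$ and a divisor $A'$ on $X'$ with $\pi^*A\sim sA'$. The divisor $A'$ is ample, and hence so are $E':=\pi^*E\otimes\cO_{X'}(A')$ and $H':=\pi^*H+A'$. By the first part of the proof, the inequality \eqref{EQ:ratio}, which is homogeneous of degree one, holds for the numbers
$$x_k(s):=\frac{c_k(E')\cdot H'^{\,n-k}}{\deg\pi}=\sum_{i=0}^k\binom{n-i}{k-i}\,c_i(E)\cdot\left(\frac{A}{s}\right)^{k-i}\cdot\left(H+\frac{A}{s}\right)^{n-k}.$$
These converge to $x_k$ as $s\to\infty$. Since $x_n>0$, we can pass to the limit.
\end{proof}

It remains to estimate the last ratio. This is the step where it matters that our bundle is the cotangent bundle.

\begin{lemma}
\label{LEM:variance}
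For every compact K\"ahler manifold of dimension $n$ one has
\begin{equation}
\label{EQ:variance}
a_{n-1}=\sum_{p=0}^n\left(6\Big(p-\frac n2\Big)^2-\frac n2\right)h_p.
\end{equation}
In particular, $a_{n-1}\leq\gamma_n\sum_p|h_p|$.
\end{lemma}

\begin{proof}
By Serre duality we have $h_p=h_{n-p}$. Together with \eqref{EQ:sum}, this gives $\sum_pp\,h_p=\frac n2a_n$. Multiplying the formula of Fact \ref{FACT:LW} by $2(-1)^n$, we get
$$\sum_pp(p-1)\,h_p=\frac{n(3n-5)}{12}\,a_n+\frac16\,a_{n-1}.$$
Since $(p-\frac n2)^2=p(p-1)+(1-n)p+\frac{n^2}{4}$, it follows that
$$\sum_p\Big(p-\frac n2\Big)^2h_p=\left(\frac{n(3n-5)}{12}+\frac{n(1-n)}{2}+\frac{n^2}{4}\right)a_n+\frac16\,a_{n-1}=\frac{n}{12}\,a_n+\frac16\,a_{n-1}.$$
Writing $a_n=\sum_ph_p$ once more, we obtain \eqref{EQ:variance}. The coefficients in \eqref{EQ:variance} lie between $-\frac n2$ and $\frac{3n^2}{2}-\frac n2=\gamma_n$, so their absolute values are at most $\gamma_n$.
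\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
Lemma \ref{LEM:ample} gives the ampleness of $K_X$, the lower bound, and $a_n=|e(X)|>0$. Since the $h_p$ are nonnegative, Lemma \ref{LEM:variance} and Equation \eqref{EQ:sum} yield
$$a_{n-1}\leq\gamma_n\,a_n.$$
We apply Lemma \ref{LEM:ratio} with $E=\Omega_X^1$, $H=K_X$ and $j=2$, and we find $a_2\leq\gamma_n^{\,n-2}a_n$. By Yau's inequality (Fact \ref{FACT:canonical}) we conclude that
$$K_X^n\leq\frac{2(n+1)}{n}\,a_2\leq\frac{2(n+1)}{n}\,\gamma_n^{\,n-2}\,|e(X)|.\qedhere$$
\end{proof}

\begin{remark}
An inequality of this kind is false for arbitrary nef bundles, even stable ones. For instance, $E=\Omega^1_{\bP^n}(2)$ is stable and globally generated, with total Chern class $(1+t)^{n+1}/(1+2t)$. If $n\geq3$ is odd, then $c_n(E)=0$, while $c_1(E)^n=(n-1)^n$.
\end{remark}

\section{The case of nonpositive curvature}
\label{SEC:curvature}

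We now apply Theorem \ref{THM:main} in the presence of a curvature condition. It costs nothing to treat submanifolds at the same time, although their induced metrics need not have nonpositive sectional curvature.

\begin{definition}
\label{DEF:admissible}
A connected compact complex manifold $X$ of dimension at least $2$ is {\textnormal{admissible}} if $e(X)\neq0$ and there is a holomorphic immersion of $X$ into a complete K\"ahler manifold of nonpositive sectional curvature.
\end{definition}

\begin{proposition}
\label{PROP:admissible}
An admissible manifold satisfies the assumptions of Theorem \ref{THM:main}. Moreover, every negatively curved compact K\"ahler manifold is admissible.
\end{proposition}

\begin{proof}
Let $f:X\to(M,\omega)$ be an immersion as in Definition \ref{DEF:admissible}, and give $X$ the K\"ahler metric $f^*\omega$. A holomorphic bisectional curvature of $M$ is a sum of two sectional curvatures with nonnegative coefficients, so it is nonpositive. By the Gauss equation the same is true on $X$. This means that $\Omega_X^1$ is Griffiths semipositive, and hence nef.

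Let $\tilde f:\tilde X\to\tilde M$ be a lift of $f$ to the universal covers. By Fact \ref{FACT:L2}(1), the K\"ahler form of $\tilde M$ has a primitive $\beta$ of at most linear growth. Since $\tilde f$ is an isometric immersion, it does not increase distances, and pulling back by $\tilde f$ does not increase the pointwise norm of forms. Therefore $\tilde f^*\beta$ is a primitive of at most linear growth of the K\"ahler form of $\tilde X$. By Fact \ref{FACT:L2}(2), the $L^2$-Hodge numbers $h^{p,q}_{(2)}$ of the covering $\tilde X\to X$ vanish for $p+q\neq n$. Atiyah's $L^2$-index theorem \cite{Ati} now gives
$$\chi(X,\Omega_X^p)=\sum_q(-1)^qh^{p,q}_{(2)}=(-1)^{n-p}\,h^{p,n-p}_{(2)},$$
so that $h_p(X)\geq0$ for every $p$.

Finally, let $X$ be negatively curved and take for $f$ the identity. The bisectional curvature is now negative, so $\Omega_X^1$ is Griffiths positive. Thus $X$ is projective and $\Omega^1_X$ is ample, and $e(X)\neq0$ by Fact \ref{FACT:positivity}(1).
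\end{proof}

\subsection{Finiteness}
\label{SUB:finiteness}
\ \\
The following statement contains the first part of Theorem B.

\begin{theorem}
\label{THM:finiteness}
Fix $n\geq2$ and $N>0$. The admissible manifolds of dimension $n$ with $|e(X)|\leq N$ form finitely many deformation classes. In particular, this holds for the negatively curved compact K\"ahler manifolds of dimension $n$ with $|e(X)|\leq N$.
\end{theorem}

\begin{proof}
By Proposition \ref{PROP:admissible} and Theorem \ref{THM:main}, these manifolds have ample canonical bundle and satisfy $K_X^n\leq C_nN$. We conclude by Remark \ref{REM:bounded}.
\end{proof}

Siu \cite{Siu} introduced the notion of strongly negative curvature. It implies that the sectional curvature is negative, and it holds for ball quotients and for the surfaces of \cite{MS}. He proved that, if $X$ is a compact K\"ahler manifold of dimension at least $2$ with strongly negative curvature, then every compact K\"ahler manifold homotopy equivalent to $X$ is biholomorphic either to $X$ or to its conjugate. Each of the finitely many diffeomorphism types given by Theorem \ref{THM:finiteness} therefore contains at most two such manifolds. This extends Wang's theorem, in its original strength, from ball quotients to Siu's class:

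\begin{corollary}
\label{COR:strong}
Fix $n\geq2$ and $N>0$. Up to biholomorphism, there are finitely many compact K\"ahler manifolds of dimension $n$ with strongly negative curvature and $|e(X)|\leq N$.
\end{corollary}

There is also a consequence for maps which are only continuous.

\begin{corollary}
Let $Y$ be a closed oriented manifold of real dimension $2n\geq4$. The negatively curved compact K\"ahler manifolds of dimension $n$ which receive a continuous map of nonzero degree from $Y$ form finitely many deformation classes.
\end{corollary}

\begin{proof}
A map $Y\to X$ of nonzero degree induces an injection in rational cohomology. Hence $|e(X)|\leq b(X)\leq b(Y)$, and Theorem \ref{THM:finiteness} applies.
\end{proof}

\subsection{Linear bounds}
\label{SUB:linear}
\ \\
We now use that the estimate of Theorem \ref{THM:main} is linear in $|e(X)|$.

\begin{theorem}
\label{THM:linear}
For every $n\geq2$ there is a constant $D_n$ such that, for each admissible manifold $X$ of dimension $n$, the following numbers are at most $D_n|e(X)|$:
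\begin{enumerate}
\item the sum $b(X;\bF)$ of the Betti numbers of $X$ over any field $\bF$;
\item the minimal number of generators of $\pi_1(X)$;
\item the simplicial volume of $X$;
\item the order of $\operatorname{Aut}(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{PROP:admissible} and Theorem \ref{THM:main}, it is enough to bound each of these numbers by a multiple of $K_X^n$. In what follows $O(K_X^n)$ denotes such a bound, with a constant depending only on $n$.

Let $H=mK_X$ be very ample, with $m$ as in Fact \ref{FACT:canonical}. Let $X=X_n\supset X_{n-1}\supset\dots\supset X_0$ be a flag of smooth sections by general members of $|H|$, with $\dim X_k=k$. The conormal sequence shows that $c(\Omega^1_{X_k})$ is the restriction of $c(\Omega_X^1)(1-H)^{k-n}$. Hence $e(X_k)$ is a linear combination of $a_0,\dots,a_k$, whose coefficients depend only on $n$ and $k$. By Fact \ref{FACT:positivity}(2) we get $|e(X_k)|=O(K_X^n)$.

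For $k\geq1$, the Lefschetz hyperplane theorem gives $b_i(X_k;\bF)\leq b_i(X_{k-1};\bF)$ for $i<k$. By Poincar\'e duality, the Betti numbers of $X_k$ outside the middle degree add up to at most $2b(X_{k-1};\bF)$. The middle one is then at most $|e(X_k)|+2b(X_{k-1};\bF)$, and so
$$b(X_k;\bF)\leq|e(X_k)|+4\,b(X_{k-1};\bF).$$
Since $X_0$ consists of $m^nK_X^n$ points, induction on $k$ gives $b(X_k;\bF)=O(K_X^n)$ for all $k$. This proves (1). It also proves (2), because $\pi_1(X)$ is a quotient of the fundamental group of the curve $X_1$, which is generated by $b_1(X_1)$ elements.

The K\"ahler--Einstein metric of Fact \ref{FACT:canonical} has volume $(2\pi)^nK_X^n/n!$. By Gromov's inequality \cite{Gro2}, the simplicial volume of a closed Riemannian manifold with Ricci curvature at least $-1$ is bounded by its volume times a constant depending only on the dimension. This gives (3).

Finally, Hacon, McKernan and Xu \cite{HMX} proved that the number of birational automorphisms of a variety of general type is bounded by its canonical volume times a constant depending only on the dimension. This gives (4).
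\end{proof}

For subvarieties of abelian varieties, the assumption on the Euler characteristic can be removed from our inequality.

\begin{corollary}
\label{COR:abelian}
If $X$ is a smooth subvariety of dimension $n\geq2$ of an abelian variety, then $K_X^n\leq C_n|e(X)|$.
\end{corollary}

\begin{proof}
If $e(X)\neq0$, then $X$ is admissible. If $e(X)=0$, then $\Omega^1_X$ is a globally generated bundle of rank $n$ with $c_n=0$, so its general section has no zeros. By \cite{PS}, every holomorphic $1$-form on a projective manifold of general type has a zero. Hence the nef divisor $K_X$ is not big, and $K_X^n=0$.
\end{proof}

\section{Ample cotangent bundles and Betti numbers}
\label{SEC:ample}

Without a curvature assumption we have no control on the signs of the $h_p$. The argument still works if we let all the Betti numbers enter the estimate.

\begin{theorem}
\label{THM:betti}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq3$ with nef cotangent bundle and $e(X)\neq0$. Then
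$$K_X^n\leq C_n\,\frac{b(X)^{n-2}}{|e(X)|^{n-3}}\leq C_n\,b(X)^{n-2}.$$
\end{theorem}

\begin{proof}
By Lemma \ref{LEM:ample}, the divisor $K_X$ is ample and $a_n=|e(X)|\geq1$. Lemma \ref{LEM:variance} and Equation \eqref{EQ:sum} give $a_{n-1}\leq\gamma_nb(X)$, while $a_{n-1}\geq0$ by Fact \ref{FACT:positivity}(2). From Yau's inequality and Lemma \ref{LEM:ratio} we then obtain
$$K_X^n\leq\frac{2(n+1)}{n}\,a_2\leq\frac{2(n+1)}{n}\,a_n\left(\frac{\gamma_n\,b(X)}{a_n}\right)^{n-2}=C_n\,\frac{b(X)^{n-2}}{|e(X)|^{n-3}}.\qedhere$$
\end{proof}

If $\Omega_X^1$ is ample, then $e(X)\neq0$ by Fact \ref{FACT:positivity}(1). For surfaces, Yau's inequality reads $K_X^2\leq3e(X)\leq3b(X)$. By Remark \ref{REM:bounded} we thus get the following, which completes the proof of Theorem D.

\begin{corollary}
\label{COR:ample}
Fix $n\geq2$ and $N>0$. The projective manifolds of dimension $n$ with ample cotangent bundle and $b(X)\leq N$ form finitely many deformation classes. In particular, their Chern numbers take only finitely many values.
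\end{corollary}

\section{Open questions}
\label{SEC:questions}

Our method leaves the following points undecided.

\begin{enumerate}
\item What is the best constant in Theorem \ref{THM:main} for negatively curved manifolds? A ball quotient has $K_X^n=(n+1)^{n-1}|e(X)|$. Hence $C_2=3$ is optimal, and in general the best constant lies between $(n+1)^{n-1}$ and $C_n$. For threefolds these two values are $16$ and $32$. Are ball quotients always extremal?
\item Can the assumption $e(X)\neq0$ be dropped from the inequality in nonpositive curvature, as in Corollary \ref{COR:abelian}? By Theorem \ref{THM:main}, this amounts to asking whether a nonpositively curved compact K\"ahler manifold of general type always has nonzero Euler characteristic. Questions of this kind are discussed in \cite{LZ}.
\item Does a linear inequality between $K_X^n$ and $|e(X)|$ hold for all the K\"ahler hyperbolic manifolds of \cite{Gro3}, where only the second assumption of Theorem A is available? Does it hold for all manifolds with ample cotangent bundle, where only the first one is?
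\item Is the deformation class of a negatively curved compact K\"ahler manifold determined by its homotopy type, up to complex conjugation? This would follow from a positive solution of Yau's problem, while Theorem \ref{THM:finiteness} gives it only up to finitely many possibilities.
\end{enumerate}

\end{document}
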